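\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ow}{\bar{w}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\cost}{cost}
\DontPrintSemicolon

\begin{document}

\title{Submodular Maximization over a Matroid $k$-Intersection:\\ The Optimal Leading Constant}
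\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the maximization of a non-negative submodular function over the intersection of $k$ arbitrary matroids. The best known approximation ratios are $k/2+o(k)$ for monotone functions and $0.819k+o(k)$ for non-monotone functions. For every $\eps>0$, we obtain a ratio of $(1/4+\eps)k+O_\eps(1)$ in both cases. The constant $1/4$ is optimal by a recent hardness result of Hajiaghayi and Mittal~\cite{HM}, who also achieved this constant for linear objectives.

The result holds for all $k$-matchoid constraints, and thus also for $k$-set packing. The running time is polynomial in both $k$ and the size of the ground set, with an exponent that depends only on $\eps$. Our algorithm rounds a fractional solution by repeatedly committing to small sets that are chosen with the help of a quadratic potential. We show that whenever no suitable set exists, one can extract an inequality separating the fractional solution from the optimum. The result does not extend to general matroid $k$-parity constraints, for which the optimal constant remains open.

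\medskip
\noindent\textbf{keywords:} submodular function, matroid intersection, matchoid, set packing, round-or-cut
\end{abstract}

\section{Introduction}\label{sec:intro}

Many packing problems ask for a valuable set that is independent in each of $k$ matroids. For such a \emph{matroid $k$-intersection} constraint, the greedy algorithm is a $(k+1)$-approximation when the objective is monotone and submodular~\cite{FNW}. Lee, Sviridenko and Vondr\'ak used local search to lower this ratio to $k+\eps$~\cite{LSV10}, and to $k/2+\eps$ for the cardinality objective~\cite{LSV13}.

For other objectives, the coefficient of $k$ has started to drop only recently. Singer and Thiery~\cite{ST25} obtained roughly $0.722k$ for linear functions. Feldman and Ward~\cite{FW} obtained $0.819k+O(\sqrt k)$ for monotone submodular functions and $0.819k+O(k^{2/3})$ for non-monotone ones. Singer and Thiery~\cite{ST26} then reached $k/2+o(k)$ in the monotone case. These three works apply to \emph{matroid $k$-parity} constraints. Between matroid $k$-intersection and matroid $k$-parity lie the \emph{$k$-matchoid} constraints, in which there may be any number of matroids, but each element takes part in at most $k$ of them. The $k$-set packing and $k$-dimensional matching constraints are of this kind.

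For linear objectives, the right coefficient is now known to be $1/4$. Hajiaghayi and Mittal~\cite{HM} and Hu, Ma, Wu, Zhang and Chen~\cite{Hu} both proved this for $k$-set packing, and the former extended their algorithm to $k$-matchoids. The lower bound holds already for the cardinality objective. Specifically, for every $\eps>0$ and every large enough $k$, approximating unweighted $k$-dimensional matching within $k/(4+\eps)$ is NP-hard under randomized reductions~\cite[Theorem~1.3]{HM}. Moreover, no algorithm making polynomially many independence queries achieves this ratio for matroid $k$-intersection~\cite[Theorem~1.5]{HM}. To our knowledge, no coefficient below $1/2$ was known for submodular objectives, even under a $k$-dimensional matching constraint. Table~\ref{tab:results} summarizes the situation.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
Objective & Previous ratio & This paper\\ \hline
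Linear & $k/4+o(k)$ \cite{HM} & $k/4+o(k)$\\
Monotone submodular & $k/2+o(k)$ \cite{ST26} & $k/4+o(k)$\\
Non-monotone submodular & $0.819k+o(k)$ \cite{FW} & $k/4+o(k)$
\end{tabular}
\caption{Approximation ratios for matroid $k$-intersection and $k$-matchoid constraints. The lower bound $k/4-o(k)$ of~\cite{HM} applies to every row.}\label{tab:results}
\end{table}

\subsection{Our Results}\label{ssc:results}

We determine the optimal coefficient for submodular objectives, whether monotone or not.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there is a randomized algorithm that runs in $(|E|+k)^{O_\eps(1)}$ time and guarantees an approximation ratio of $(1/4+\eps)k+O_\eps(1)$ for maximizing a non-negative (not necessarily monotone) submodular function $f\colon 2^E\to\mathbb{R}_{\ge0}$ under a $k$-matchoid constraint. In particular, this holds for matroid $k$-intersection and $k$-set packing constraints.
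\end{theorem}

Let us first recall the approach of~\cite{HM}, from which we take the outline of our algorithm. One scales a fractional solution down by $k$, and tracks a quadratic potential that rewards weight and penalizes pairs of conflicting elements. The algorithm then repeatedly commits to a small set whose neighbors can be deleted at a cost, in potential, of about $1/4$ per unit of weight gained. If no such set is found, it cuts off the fractional solution, following the round-or-cut method of Carr et al.~\cite{CFLP}. For matroids, conflicts are pairs of parallel elements, and longer circuits are dealt with by contraction. A related potential appears in~\cite{Hu}.

A linear algorithm cannot simply be run on surrogate weights, since the set it returns may consist of elements that duplicate each other's value. We therefore let the fractional solution \emph{declare} a weight for each element, and commit to a set only if its true marginal value, given everything chosen so far, covers its declared weight. This makes the available sets depend on the history of the rounding, and we develop an analysis that permits such dependence. It has three components.
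\begin{compactitem}
\item Cheap sets are found as random subsets of a \emph{star}, that is, of a set of elements with a common neighbor. Here the constant $1/4$ comes from the averaging argument behind Mantel's theorem. We do not need the local distributions used in~\cite{HM,Hu}.
\item The conflict graph is learned while rounding. A second potential, which measures dense flats, shows that long circuits block few elements.
\item Each commitment is drawn at random from a large family of nearly independent candidates. A third potential shows that such choices leave most stars of the optimal solution usable. Hence, if no candidate exists, then few of the remaining elements belong to the optimal solution, and this is our cut. The same randomization lets us handle non-monotone functions.
\end{compactitem}

Our proof does not invoke the algorithms of~\cite{HM,Hu}. For linear objectives, it removes the factor depending arbitrarily on $k$ from the running time of the $k$-matchoid algorithm of~\cite{HM}, although our exponent depends worse on $\eps$.

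Unlike the results of~\cite{FW,ST26}, Theorem~\ref{thm:main} does not cover general matroid $k$-parity constraints. Lemmata~\ref{lem:blocked} and~\ref{lem:overloaded} rely on the constraint being split among many matroids, each containing an element at most once, and we were unable to remove this requirement. For matroid $k$-parity, the optimal coefficient is only known to lie between $1/4$ and $1/2$, even for the cardinality objective.

\subsection{Additional Related Work}

For $k$-set packing, Ward~\cite{Ward} obtained $k/2+O(1)$ for monotone submodular objectives. Prior to~\cite{HM,Hu}, the best ratio for linear objectives was roughly $0.4226k$, due to Taziki and Zenklusen~\cite{TZ}, who also group sets into stars. The lower bound of $k/4$ improves over bounds of $k/12$~\cite{LST} and $k/8$~\cite{MZ}.

Our reduction to bounded weights combines several known tools: the sampling greedy algorithm of Feldman, Harshaw and Karbasi~\cite{FHK}, weight classes separated by gaps as in~\cite{HM,Hu}, and the algorithm-independent weights that Feldman and Ward~\cite{FW} assign to the optimal solution.

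\paragraph{Paper Structure.} Section~\ref{sec:prelim} fixes notation and collects basic facts. Section~\ref{sec:alg} presents our main algorithm, which works with declared weights from a bounded range, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:general} uses this algorithm to prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

For a vector $x$ and a set $X$, we write $x(X)\triangleq\sum_{e\in X}x_e$. We abbreviate $X\cup\{e\}$ to $X+e$.

\subsection{Constraint Preliminaries}

\paragraph{Matchoids.} A $k$-matchoid on $E$ is a collection of matroids $\cM_i$ on ground sets $E_i\subseteq E$, given by independence oracles, such that each element lies in at most $k$ of the sets $E_i$. By adding a free matroid, we may assume that each element lies in at least one. A set $S$ is \emph{feasible} if $S\cap E_i$ is independent in $\cM_i$ for every $i$.

Let $r_i(X)$ and $\spn_i(X)$ be the rank and the span of $X\cap E_i$ in $\cM_i$, and note that $\sum_i r_i(X)\le k|X|$. We also define
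\[
r_i(X\mid Y)\triangleq r_i(X\cup Y)-r_i(Y)\qquad\text{and}\qquad \delta_i(X\mid Y)\triangleq|X\cap E_i|-r_i(X\mid Y)\enspace.
\]
Thus, $\delta_i(X\mid Y)$ is the nullity of $X$ after contracting $Y$, where the elements spanned by $Y$ count as loops. The following facts are immediate from the submodularity of $r_i$.

\begin{observation}\label{obs:nullity}
For every $i$, the following hold.
\begin{compactenum}
\item $\delta_i(X\mid Y)$ is non-decreasing in $X$ and in $Y$. If $X\cap X'=\emptyset$, then $\delta_i(X\cup X'\mid Y)=\delta_i(X\mid Y)+\delta_i(X'\mid X\cup Y)$.
\item $\delta_i(X\mid Y\cup T)-\delta_i(X\mid Y)=r_i(X\mid Y)-r_i(X\mid Y\cup T)\le\min\{|T|,\delta_i(T\mid X\cup Y)\}$.\label{it:swap}
\item If $O$ is feasible, then $\delta_i(O\mid Y)\le r_i(Y)$. Hence, there is a set $O_i\subseteq O\cap E_i$ with $|O_i|\le r_i(Y)$ and $\delta_i(O\setminus O_i\mid Y)=0$.\label{it:drop}
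\end{compactenum}
\end{observation}

In particular, if $O$ and $S$ are feasible, then removing at most $k|S|$ elements from $O$ leaves a set that is disjoint from $S$ and can be feasibly added to it.

\begin{lemma}\label{lem:pairs}
In a loopless matroid of nullity $n$, there is a collection of at most $n^2$ pairs of distinct elements such that every circuit contains one of the pairs.
\end{lemma}
\begin{proof}
The complement of a base has $n$ elements and meets every circuit. Fix one such complement $Z$, and for each $e\in Z$, let $Z_e$ be the complement of a base containing $e$. Take the pairs $\{e,e'\}$ with $e\in Z$ and $e'\in Z_e$.
\end{proof}

\paragraph{Closures.} Let $\cP$ be the set of vectors $x\in[0,1]^E$ obeying $x(Z)\le r_i(Z)$ for all $i$ and $Z\subseteq E_i$. Given $x\in\cP$ and $\lambda>1$, a \emph{$\lambda$-closure} of a set $Y$ in $\cM_i$ is a flat $F$ that maximizes $x(F)-\lambda r_i(F)$ over all sets with $Y\cap E_i\subseteq F\subseteq E_i$. The span of a maximizer is a maximizer, so closures exist. Computing a closure and separating over $\cP$ both reduce to submodular minimization, and thus take polynomial time~\cite{GLS}.

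\begin{lemma}\label{lem:closure}
If $F$ is a $\lambda$-closure of $Y$ in $\cM_i$, then $r_i(F)\le\frac{\lambda}{\lambda-1}\,r_i(Y)$, and $x(Z\setminus F)\le\lambda\, r_i(Z\mid F)$ for every $Z\subseteq E_i$.
\end{lemma}
\begin{proof}
Comparing $F$ with $Y\cap E_i$ gives $-\lambda r_i(Y)\le x(F)-\lambda r_i(F)\le(1-\lambda)r_i(F)$. Comparing $F$ with $F\cup Z$ gives the second inequality.
\end{proof}

\subsection{Objective Function Preliminaries}

For a set function $f$, let $f(T\mid S)\triangleq f(S\cup T)-f(S)$ and $f(e\mid S)\triangleq f(\{e\}\mid S)$. The function is \emph{submodular} if $f(e\mid S)\ge f(e\mid S')$ whenever $S\subseteq S'$ and $e\notin S'$. Set functions are accessed through value oracles. An algorithm has approximation ratio $\rho$ if it always returns a feasible set, and the expected value of this set is at least $\OPT/\rho$.

\begin{lemma}[{Buchbinder et al.~\cite[Lemma~2.2]{BFNS}}]\label{lem:BFNS}
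Let $f$ be non-negative and submodular, and let $P$ be a random set containing each element with probability at most $p$ (not necessarily independently). Then $\bE[f(O\cup P)]\ge(1-p)f(O)$ for every fixed set $O$.
\end{lemma}

\section{Main Algorithm}\label{sec:alg}

From now on, fix $\eps$ such that $1/\eps$ is an integer of size at least $100$, and let
\[
B\triangleq\eps^{-2/\eps},\quad D\triangleq B/\eps,\quad L\triangleq D^{2D},\quad M\triangleq16^D,\quad \xi\triangleq\frac{\eps}{8BM},\quad \kappa\triangleq\lfloor k^{1/32}\rfloor\enspace.
\]
Only $\kappa$ depends on $k$. We assume that $k$ is large enough in terms of $\eps$, and the $O(\cdot)$ notation hides factors depending only on $\eps$.

The main algorithm gets a set $V$ of \emph{items}. Each item $v$ is a copy of an element of $E$, and has a declared weight $w_v\in[1,B]$ that is an integer power of $(1-\eps)^2$. The algorithm also gets a $k$-matchoid on $V$ in which no feasible set contains two copies of one element, and a set function $g$ on $E$. We evaluate $g$ on a set of items by passing to the underlying elements. In this section and the next, the notation of Section~\ref{sec:prelim} refers to the matchoid on $V$.

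The algorithm competes with the feasible sets whose declared weights remain credible after a small random set is added to the solution.

\begin{definition}\label{def:robust}
For a feasible set $O\subseteq V$ and a set $P\subseteq E$, let $\sigma_O(P)$ be the minimum size of a set $Z\subseteq O$ such that $g(T\mid P)\ge w(T)$ for all $T\subseteq O\setminus Z$. We call $O$ \emph{robust} if $\bE[\sigma_O(P)]\le\xi w(O)/2$ for every random set $P$ of elements underlying items of $V$ that always has size at most $4w(O)/k$ and contains each element with probability at most $1/\kappa$.
\end{definition}

\begin{proposition}\label{prop:main}
There is a randomized algorithm that runs in $(|V|+k)^{O(1)}$ time and returns a feasible set $S\subseteq V$ with $g(S\mid\emptyset)\ge w(S)$. Furthermore, $\bE[w(S)]\ge(1-42\eps)\cdot 4w(O)/k$ for every robust feasible set $O$.
\end{proposition}

The heart of this algorithm is Algorithm~\ref{alg:round}, which attempts to round a point $x\in\cP$ of weight $W\triangleq\sum_v w_vx_v>0$. We now define the objects it uses.

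\paragraph{The conflict graph.} For each matroid, we keep a loopless graph $G_i$ on $E_i$, viewed as a symmetric set of ordered pairs. Let $N(v)$ be the set of neighbors of $v$ in $\bigcup_iG_i$, let $N(T)\triangleq\bigcup_{t\in T}N(t)$, and let $N[T]\triangleq N(T)\cup T$. The graphs are initially empty. They stay fixed during an execution of Algorithm~\ref{alg:round}, but an execution may end by requesting an update to them.

Given the current solution $S$, let $F_i$ be a $2$-closure of $S$ in $\cM_i$. Let $H_i$ consist of the pairs of distinct items of $E_i\setminus F_i$ that are parallel in $\cM_i/F_i$. The mass of the conflicts of an item $t$ that are still missing from the graphs is
\[
d(t)\triangleq\sum_i x(\{u\mid(t,u)\in H_i\setminus G_i\})\enspace.
\]

\paragraph{The potential.} Each item $v$ is either active or inactive, and has an integer level $j_v\ge0$. Let $z_v\triangleq2^{j_v}x_v/k$ if $v$ is active, and $z_v\triangleq0$ otherwise. Let $\mu_v\triangleq\sqrt{w_v}\,z_v$, and define
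\begin{gather*}
\cE(X)\triangleq\sum_{u\in X}\mu_u\cdot\mu(N(u)\cap X)\enspace,\qquad
\Phi\triangleq\sum_{v\in V}\Big(2-\frac{j_v}{2D}\Big)w_vz_v-\cE(V)\enspace,\\
c_v\triangleq\Big(2-\frac{j_v}{2D}\Big)w_vz_v-2\mu_v\cdot\mu(N(v))\enspace.
\end{gather*}
Since the graphs have no loops, incrementing $j_v$ increases $\Phi$ by $c_v-w_vz_v/D$, and deactivating a set $X$ decreases $\Phi$ by $c(X)+\cE(X)$. Accordingly, we define
\[
\cost(T)\triangleq c(N(T))+\cE(N(T))\enspace.
\]
To \emph{stabilize} means to apply the following two moves as long as possible: deactivate an item with $c_v<0$, or increment the level of an item with $c_v>w_vz_v/D$. Both moves increase $\Phi$. The second one requires $j_v<4D-2$, and items are never reactivated. Thus, an entire execution makes $O(|V|)$ moves.

\begin{observation}\label{obs:stable}
After stabilization, every active item $v$ obeys
\[
0\le c_v\le w_vz_v/D\enspace,\qquad z_v\le Mx_v/k\enspace,\qquad \mu(N(v))\le\sqrt{w_v}\enspace.
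\]
Moreover, $0\le\cost(T)\le\eps|T|+\cE(N(T))$ for every set $T$ of active items.
\end{observation}
\begin{proof}
The first two bounds follow from the above discussion, and the third from $c_v\ge0$. Finally, $c(N(T))\le(\sqrt B/D)\,\mu(N(T))\le(B/D)|T|=\eps|T|$.
\end{proof}

In each iteration, Algorithm~\ref{alg:round} collects many candidates for addition to $S$. We denote by $Y$ the union of the candidates collected so far in the iteration.

\begin{definition}\label{def:acceptable}
An item $t$ is \emph{eligible} if it is active, $t\notin S$, $S+t$ is feasible and $d(t)\le k/\kappa$. A non-empty set $T$ of at most $L$ eligible items is \emph{acceptable} if
\begin{compactenum}[(a)]
\item $\cost(T)\le(1/4+9\eps)\,w(T)$;
\item $S\cup T$ is feasible and $g(T\mid S)\ge w(T)$;
\item $T$ and $Y$ share no underlying element, and $\sum_i\delta_i(T\mid F_i\cup Y)\le k/\kappa^{13}$; and
\item $\sum_i x\big(\spn_i(F_i\cup T)\setminus(F_i\cup N[T])\big)\le3Lk/\kappa$.
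\end{compactenum}
\end{definition}

\begin{algorithm}[ht]
Let $S\gets\emptyset$ and $K\gets\lceil\kappa^{18}W/k\rceil$.\;
Set all levels to $0$, and activate the items with $x_v>0$.\;
\While{$w(S)<(1-40\eps)\cdot4W/k$}{
  Stabilize, and compute $F_i$ and $H_i$ for every $i$.\;
  \lIf{$\sum_t x_t\,d(t)>kW/\kappa^2$}{\Return the \emph{update} $G_i\gets G_i\cup H_i$ (for all $i$).}
  Let $Y\gets\emptyset$.\;
  \For{$j=1$ \KwTo $K$}{
    \lIf{no set is acceptable}{\Return \emph{failure} and the set $U$ of eligible items.}
    Let $T_j$ be an acceptable set, and update $Y\gets Y\cup T_j$.\;
  }
  Choose $T$ uniformly at random from $T_1,\dotsc,T_K$.\;
  Update $S\gets S\cup T$, and deactivate $N(T)$.\;
}
\Return \emph{success} and the set $S$.
\caption{\textsc{Rounding Attempt} $(x,\{G_i\})$}\label{alg:round}
\end{algorithm}

Acceptable sets can be found by enumeration, so Algorithm~\ref{alg:round} runs in $(|V|+k)^{O(1)}$ time. By condition~(b), the set $S$ is always feasible and obeys $g(S\mid\emptyset)\ge w(S)$. We often use the fact that every iteration starts with
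\begin{equation}\label{eq:size}
|S|<4W/k\enspace,\qquad\text{and hence}\qquad \sum_ir_i(S)\le4W\quad\text{and}\quad\sum_ir_i(F_i)\le8W\enspace.
\end{equation}

\section{Analysis of the Main Algorithm}\label{sec:analysis}

In this section we prove Proposition~\ref{prop:main}. Section~\ref{ssc:graph} shows that there are few updates and that the conflict graph stays sparse. Section~\ref{ssc:eligible} shows that the set $U$ returned on failure has a large $x$-mass. Sections~\ref{ssc:stars} and~\ref{ssc:O} show that, in expectation, $U$ contains few items of a robust set. Section~\ref{ssc:cut} turns this discrepancy into a cut.

\subsection{Bounding the Conflict Graph}\label{ssc:graph}

\begin{lemma}\label{lem:graph}
Fix $x$, start with empty graphs, and execute Algorithm~\ref{alg:round} repeatedly while applying its updates. Then fewer than $2\kappa^2$ updates occur, and at all times
\[
x(N(u))\le4\kappa^2k\quad\forall\,u\in V\qquad\text{and}\qquad\sum_uw_ux_u\cdot x(N(u))\le(1+2\eps)kW\enspace.
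\]
\end{lemma}
\begin{proof}
Suppose that $J\le2\kappa^2$ updates have occurred, and let $C_i$ be a $(1+\eps)$-closure of the union of the $J$ flats $F_i$ used by these updates. By~\eqref{eq:size} and Lemma~\ref{lem:closure}, $\sum_ix(C_i)\le\sum_ir_i(C_i)\le16JW/\eps$.

By Lemma~\ref{lem:closure}, each update gives an item new neighbors of mass at most $2$ in $G_i$. Thus, its neighbors in $G_i$ have mass at most $2J$, which implies the first bound. Now let $(u,v)\in G_i$ with $u\notin C_i$. Since $u$ and $v$ are parallel after contracting a subset of $C_i$, we have $v\in\spn_i(C_i+u)\setminus C_i$. Hence, the neighbors of such an item $u$ in $G_i$ have mass at most $1+\eps$. Altogether,
\[
\sum_i\sum_{(u,v)\in G_i}w_ux_ux_v\le(1+\eps)kW+2JB\cdot\frac{16JW}{\eps}\le(1+2\eps)kW\enspace,
\]
where the last inequality holds since $J^2=O(\kappa^4)$. This implies the second bound. Each update increases the leftmost side by more than $kW/\kappa^2$, so $J$ cannot reach $2\kappa^2$.
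\end{proof}

In the rest of the analysis, the graphs are assumed to arise as in Lemma~\ref{lem:graph}.

\subsection{Counting the Eligible Items}\label{ssc:eligible}

An item may be blocked by $S$ through a long circuit, without being a neighbor of $S$. Counting such items directly is difficult because a single addition can span a heavy flat that earlier additions have almost spanned. We therefore use a potential that counts almost spanned flats as well.

\begin{lemma}\label{lem:blocked}
At the start of every iteration, the items $t\notin N[S]$ for which $S+t$ is infeasible have total $x$-mass $O(W/\kappa)$.
\end{lemma}
\begin{proof}
Let $\Lambda\triangleq2(L+1)$, and define
\[
h_i(S)\triangleq\max_{Z\subseteq E_i}\big[x(Z\setminus N[S])-\Lambda\,r_i(Z\mid S)\big]\enspace.
\]
Taking $Z=\spn_i(S)$ shows that the mass in question is at most $\sum_ih_i(S)$. Moreover, $h_i(\emptyset)=0$ because $x\in\cP$. We claim that adding $T$ to $S$ increases $h_i$ by at most
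\begin{equation}\label{eq:hinc}
\Lambda\,\delta_i(T\mid F_i)+x\big(\spn_i(F_i\cup T)\setminus(F_i\cup N[T])\big)\enspace.
\end{equation}
Given the claim, conditions~(c) and~(d) imply that each iteration increases $\sum_ih_i$ by $O(k/\kappa)$, and the lemma follows from~\eqref{eq:size}.

To prove the claim, fix $Z\subseteq E_i$, and let $Z_1\triangleq Z\cap F_i$ and $\rho\triangleq r_i(Z\mid F_i\cup T)$. Since $F_i$ contains $S\cap E_i$, submodularity and part~\ref{it:swap} of Observation~\ref{obs:nullity} give
\[
r_i(Z\mid S\cup T)\ge r_i(Z_1\mid S\cup T)+\rho\ge r_i(Z_1\mid S)-\delta_i(T\mid F_i)+\rho\enspace.
\]
Therefore,
\[
x(Z\setminus N[S\cup T])-\Lambda\,r_i(Z\mid S\cup T)\le h_i(S)+\Lambda\,\delta_i(T\mid F_i)+\big[x(Z\setminus(F_i\cup N[T]))-\Lambda\rho\big]\enspace.
\]
If $\rho=0$, then $Z\subseteq\spn_i(F_i\cup T)$, and the bracket is at most the second term of~\eqref{eq:hinc}. If $\rho\ge1$, then the bracket is non-positive, since Lemma~\ref{lem:closure} gives $x(Z\setminus F_i)\le2r_i(Z\mid F_i)\le2(\rho+L)\le\Lambda\rho$.
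\end{proof}

\begin{lemma}\label{lem:Ularge}
If Algorithm~\ref{alg:round} fails, then $x(U)\ge4\xi W$.
\end{lemma}
\begin{proof}
Since $\sqrt{w_uw_v}\le(w_u+w_v)/2$, Lemma~\ref{lem:graph} shows that initially $\cE(V)\le(1+2\eps)W/k$, and hence $\Phi\ge(1-2\eps)W/k$. By condition~(a), until the failure $\Phi$ has decreased by at most
\[
(1/4+9\eps)\,w(S)\le(1+36\eps)(1-40\eps)W/k\le(1-4\eps)W/k\enspace.
\]
Thus, $\Phi\ge2\eps W/k$ at the failure. Since $\Phi\le2\sum_vw_vz_v$ and $z\le Mx/k$, the active items have $x$-mass at least $\eps W/(BM)=8\xi W$.

It remains to bound the mass of the active items that are not eligible. The items of $S$ have mass at most $4W/k$. No active item lies in $N(S)$, so by Lemma~\ref{lem:blocked}, the active items that cannot be added to $S$ have mass $O(W/\kappa)$. Finally, no update was requested, so the items with $d(t)>k/\kappa$ have mass at most $W/\kappa$. These three bounds sum to at most $4\xi W$.
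\end{proof}

\subsection{Finding Cheap Stars}\label{ssc:stars}

This section concerns only the graph and a stabilized state. Call an active item $t$ \emph{light} if $\mu(N(t))\le1/2$. Call an active item $a\in N(t)$ a \emph{center} for $t$ if
\[
\cE(N(t)\setminus N(a))\le(1/4+\eps)\,w_t\enspace.
\]

\begin{lemma}\label{lem:centers}
If an active item $t$ is not light, then its centers have total $\mu$-mass at least $\eps$.
\end{lemma}
\begin{proof}
Let $m\triangleq\mu(N(t))$ and $m_u\triangleq\mu(N(u)\cap N(t))$. Draw $a\in N(t)$ with probability $\mu_a/m$. An item $u$ is outside $N(a)$ with probability $1-m_u/m$, so
\[
\bE\big[\cE(N(t)\setminus N(a))\big]\le\sum_{u\in N(t)}\mu_u\,m_u\Big(1-\frac{m_u}{m}\Big)\le\frac{m^2}{4}\le\frac{w_t}{4}\enspace.
\]
By Markov's inequality, $a$ is a center with probability at least $1-1/(1+4\eps)\ge2\eps$. The lemma follows since $m>1/2$.
\end{proof}

Items with a common center $a$ pay for deleting $N(a)$ only once. The next lemma shows that, at a suitable scale, the interactions between their other neighbors are negligible.

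\begin{lemma}\label{lem:star}
Let $I$ be a set of at least $L$ active items that have a common center $a$. There is an integer $1\le\ell\le L$ such that a uniformly random subset $T\subseteq I$ of size $\ell$ obeys condition~(a) with probability at least $\eps/B$.
\end{lemma}
\begin{proof}
Let $n_u\triangleq|N(u)\cap I|$, and note that $\sum_u\mu_un_u=\sum_{t\in I}\mu(N(t))\le\sqrt B\,|I|$. Consider the $D$ values $\ell\in\{D^2,D^4,\dotsc,D^{2D}\}$, and let $p\triangleq\ell/|I|$. The sets $X_\ell\triangleq\{u\mid1/D<pn_u\le D\}$ are disjoint, so we can fix $\ell$ with $\sum_{u\in X_\ell}\mu_un_u\le\sqrt B\,|I|/D$.

Call $u$ \emph{popular} if $pn_u>1/D$. Since $\Pr[u\in N(T)]\le pn_u$, the expected $\mu$-mass of the popular items in $N(T)$ is at most
\[
\sum_{u\in X_\ell}\mu_u\,pn_u+\sum_{u:\,pn_u>D}\mu_u\le\frac{2\sqrt B\,\ell}{D}\enspace.
\]
The quantity $\cE(N(T))$ is the sum of $\mu_u\mu_v$ over the ordered pairs of adjacent items in $N(T)$. By Observation~\ref{obs:stable}, the pairs with an endpoint in a set $Z$ contribute at most $2\sqrt B\,\mu(Z)$ to this sum. Every pair belongs to at least one of the following classes.
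\begin{compactitem}
\item Pairs with a popular endpoint. These contribute at most $4B\ell/D=4\eps\ell$ in expectation.
\item Pairs with an endpoint in $N(a)$. These contribute at most $2B\le\eps\ell$.
\item Pairs contained in $N(t)\setminus N(a)$ for some $t\in T$. These contribute at most $(1/4+\eps)w(T)$.
\item Pairs $(u,v)$ of non-popular items with $u\in N(t)$ and $v\in N(t')$ for distinct $t,t'\in T$. A given pair is of this kind with probability at most $p^2n_un_v\le pn_u/D$. Thus, these pairs contribute at most $(\sqrt B/D)\,p\sum_u\mu_un_u\le\eps\ell$ in expectation.
\end{compactitem}
Together with Observation~\ref{obs:stable}, this gives $\bE[\cost(T)]\le(1/4+\eps)\bE[w(T)]+7\eps\ell$. Since $\ell\le w(T)\le B\ell$, the variable $\cost(T)-(1/4+9\eps)w(T)$ has expectation at most $-\eps\ell$, and is never below $-B\ell$. It is therefore negative with probability at least $\eps/B$.
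\end{proof}

\subsection{Bounding the Eligible Items of \texorpdfstring{$O$}{O}}\label{ssc:O}

Fix a robust feasible set $O$ with $W\le w(O)\le2W$, so that $|O|\le2W$. Fix also the graphs $G_i$, and consider one execution of Algorithm~\ref{alg:round}. We set $U\triangleq\emptyset$ if this execution does not fail. Our goal is to show that $\bE[|O\cap U|]\le2\xi W$.

The main difficulty is that items of $O$ that can each be added to $S$ need not be addable together. To control this, before the execution we partition $O\cap N(a)$, for every item $a$, into \emph{blocks} of size $\kappa^5$ and at most one smaller block. Blocks of different items are regarded as distinct. A block $Q$ is \emph{overloaded} if the execution fails, and at that time $\delta_i(Q\mid S)>2L$ for some $i$. Let $b_a$ be the number of overloaded blocks of $a$.

\begin{lemma}\label{lem:overloaded}
It holds that $\bE\big[\sum_a(x_a/k)\,b_a\big]=O(W/\kappa^6)$.
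\end{lemma}
\begin{proof}
We first show that any fixed family $\cQ$ of pairwise disjoint blocks contains $O(W/\kappa^{13})$ overloaded blocks in expectation. Define
\[
\psi_i(S)\triangleq\max_{\cA\subseteq\cQ}\Big[\delta_i\big(\textstyle\bigcup\cA\mid S\big)-2L|\cA|\Big]\enspace.
\]
We have $\psi_i(\emptyset)=0$ because $O$ is feasible. By Observation~\ref{obs:nullity}, $\delta_i(\cdot\mid S)$ is superadditive on disjoint sets. Hence, at a failure, $\cQ$ has at most $\sum_i\psi_i(S)$ overloaded blocks.

Consider an iteration that starts with the solution $S$. Let $\cA_i\subseteq\cQ$ maximize $\delta_i(\bigcup\cA\mid S)-L|\cA|$, in which the penalty is halved, and let $Z_i\triangleq\bigcup\cA_i$. Then $L|\cA_i|\le\delta_i(Z_i\mid S)\le r_i(S)$, so~\eqref{eq:size} gives
\begin{equation}\label{eq:Zrank}
\sum_ir_i(S\cup Z_i)\le\sum_i(1+\kappa^5/L)\,r_i(S)\le8\kappa^5W\enspace.
\end{equation}
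We claim that every set $T$ of at most $L$ items obeys
\begin{equation}\label{eq:psiinc}
\psi_i(S\cup T)\le\psi_i(S)+\delta_i(T\mid S\cup Z_i)\enspace.
\end{equation}
Indeed, given $\cA\subseteq\cQ$, let $X\triangleq\bigcup(\cA\cap\cA_i)$ and $X'\triangleq\bigcup(\cA\setminus\cA_i)$. By Observation~\ref{obs:nullity},
\begin{align*}
\delta_i(X\cup X'\mid S\cup T)&\le\delta_i(X\mid S\cup T)+\delta_i(X'\mid S\cup T\cup Z_i)\\
&\le\delta_i(X\mid S)+\delta_i(T\mid S\cup Z_i)+\delta_i(X'\mid S\cup T\cup Z_i)\enspace.
\end{align*}
The last term is at most $2L|\cA\setminus\cA_i|$. This is clear if $\cA\subseteq\cA_i$. Otherwise, this term is at most $L+\delta_i(X'\mid S\cup Z_i)$, and $\delta_i(X'\mid S\cup Z_i)\le L|\cA\setminus\cA_i|$ by the choice of $\cA_i$. Subtracting $2L|\cA|$ from both sides now proves~\eqref{eq:psiinc}.

Suppose that the iteration collects all of its candidates $T_1,\dotsc,T_K$. For every set $X$,
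\[
\sum_jr_i(T_j\mid X)\ge r_i\big(\textstyle\bigcup_jT_j\big)-r_i(X)=\displaystyle\sum_jr_i(T_j\mid T_1\cup\dotsb\cup T_{j-1})-r_i(X)\enspace.
\]
Applying this with $X=S\cup Z_i$, and using~\eqref{eq:Zrank} and condition~(c), we get
\[
\frac1K\sum_j\sum_i\delta_i(T_j\mid S\cup Z_i)\le\frac{8\kappa^5W}{K}+\frac{k}{\kappa^{13}}\le\frac{9k}{\kappa^{13}}\enspace.
\]
The sets $Z_i$ do not depend on which candidate is chosen, so this bounds the expectation of the non-negative increments in~\eqref{eq:psiinc}, summed over $i$. A failing execution makes at most $4W/k$ choices. Hence, the expected number of overloaded blocks in $\cQ$ is at most $36W/\kappa^{13}$.

We now choose $\cQ$ at random, independently of the execution. Sample each block of each item $a$ independently with probability $x_a/(8\kappa^7k)$, and keep the sampled blocks that meet no other sampled block. By Lemma~\ref{lem:graph}, the sampling probabilities of the blocks containing a given item sum to at most $1/(2\kappa^5)$. Thus, each block of $a$ is kept with probability at least $x_a/(16\kappa^7k)$. The expectation in the lemma is therefore at most $16\kappa^7\cdot36W/\kappa^{13}$.
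\end{proof}

Suppose that the execution fails, and let $S$, $Y$, $F_i$ and $\mu$ denote the values at that time. Using part~\ref{it:drop} of Observation~\ref{obs:nullity}, choose sets $O_i,O'_i\subseteq O\cap E_i$ with
\[
|O_i|\le r_i(F_i\cup Y),\quad\delta_i(O\setminus O_i\mid F_i\cup Y)=0,\qquad|O'_i|\le r_i(S),\quad\delta_i(O\setminus O'_i\mid S)=0\enspace.
\]
Let $P$ be the set of elements underlying $S$. We call an item of $O$ \emph{bad} if it
\begin{compactenum}
\item belongs to a fixed set $Z$ attaining $\sigma_O(P)$ in Definition~\ref{def:robust};
\item shares its underlying element with an item of $Y$;
\item belongs to more than $k/(L\kappa^{13})$ of the sets $O_i$; or
\item belongs to more than $\kappa$ of the sets $O'_i$.
\end{compactenum}
If the execution does not fail, then we let $P\triangleq\emptyset$, and no item is bad.

\begin{lemma}\label{lem:bad}
The expected number of bad items is at most $\xi W+O(W/\kappa)$.
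\end{lemma}
\begin{proof}
We have $|P|\le4W/k\le4w(O)/k$. The candidates of an iteration share no underlying elements, and $P$ results from at most $4W/k$ choices. Thus, each element lies in $P$ with probability at most $4W/(kK)\le1/\kappa$. Since $O$ is robust, the expected number of bad items of the first kind is at most $\xi w(O)/2\le\xi W$.

The number of items of the second kind is at most $|Y|\le L(K-1)\le L\kappa^{18}W/k$. By~\eqref{eq:size}, $\sum_i|O_i|\le8W+k|Y|=O(\kappa^{18}W)$, so there are $O(\kappa^{31}W/k)$ items of the third kind. Both bounds are $O(W/\kappa)$. Finally, $\sum_i|O'_i|\le4W$, so there are at most $4W/\kappa$ items of the fourth kind.
\end{proof}

Let $U^*$ consist of the items of $O\cap U$ that are not bad, and let $U^*_a$ consist of the items of $U^*$ for which $a$ is a center. The absence of acceptable sets restricts these sets as follows.

\begin{lemma}\label{lem:nostar}
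If the execution fails, then no item of $U^*$ is light. Moreover, $|Q\cap U^*_a|<\kappa^2$ for every item $a$ and every block $Q$ of $a$ that is not overloaded.
\end{lemma}
\begin{proof}
Every set $T\subseteq U^*$ of at most $L$ items obeys $g(T\mid S)\ge w(T)$. It also obeys condition~(c), since it shares no element with $Y$ and
\begin{equation}\label{eq:TOi}
\sum_i\delta_i(T\mid F_i\cup Y)\le\sum_i|T\cap O_i|\le k/\kappa^{13}\enspace.
\end{equation}
If $t\in U^*$ were light, then $\{t\}$ would be acceptable. Indeed, its cost is at most $\eps+1/4$ by Observation~\ref{obs:stable}, the set $S+t$ is feasible, and the sum in condition~(d) is at most $d(t)\le k/\kappa$. This proves the first part.

For the second part, assume towards a contradiction that $Q\cap U^*_a$ has a subset $I$ of size $\kappa^2$. Let $T\subseteq I$ be the random set of Lemma~\ref{lem:star}. It obeys condition~(a) with probability at least $\eps/B$, and it contains any two given items with probability at most $L^2/\kappa^4$. It suffices to show that the two remaining requirements, namely feasibility and condition~(d), fail with probability $O(1/\kappa)$.

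\paragraph{Feasibility.} The items of $I$ are eligible, so none of them is a loop of $\cM_i/S$. Since $Q$ is not overloaded, $\delta_i(I\mid S)\le2L$ for every $i$. Since no item of $I$ is bad, $\sum_i\delta_i(I\mid S)\le\sum_i|I\cap O'_i|\le\kappa^3$. By Lemma~\ref{lem:pairs}, the set $S\cup T$ is infeasible with probability at most
\[
\frac{L^2}{\kappa^4}\sum_i\delta_i(I\mid S)^2\le\frac{2L^3}{\kappa}\enspace.
\]

\paragraph{Condition~(d).} By~\eqref{eq:TOi}, at most $k/\kappa^{13}$ indices $i$ have $T\cap O_i\ne\emptyset$. By Lemma~\ref{lem:closure}, each of them contributes at most $2L$ to the sum in condition~(d), for a total of at most $Lk/\kappa$.

For every $i$, the set $I_i\triangleq(I\cap E_i)\setminus O_i$ is independent in $\cM_i/F_i$. Hence, each $u\in\spn_i(F_i\cup I_i)\setminus F_i$ is spanned in $\cM_i/F_i$ by a unique minimal set $C_{i,u}\subseteq I_i$, which is non-empty. If $T\cap O_i=\emptyset$, then the items of $\spn_i(F_i\cup T)\setminus F_i$ are those with $C_{i,u}\subseteq T$.

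If $C_{i,u}=\{t\}\subseteq T$ and $u\notin N[T]$, then $(t,u)\in H_i\setminus G_i$. Such pairs $(i,u)$ thus contribute at most $\sum_{t\in T}d(t)\le Lk/\kappa$. The pairs $(i,u)$ with $|C_{i,u}|\ge2$ have total mass at most $\sum_i2|I_i|\le2k\kappa^2$ by Lemma~\ref{lem:closure}, and each of them has $C_{i,u}\subseteq T$ with probability at most $L^2/\kappa^4$. By Markov's inequality, they contribute more than $Lk/\kappa$ with probability at most $2L/\kappa$. Outside this event, condition~(d) holds.
\end{proof}

\begin{lemma}\label{lem:Usmall}
It holds that $\bE[|O\cap U|]\le2\xi W$.
\end{lemma}
\begin{proof}
If the execution fails, then Lemmata~\ref{lem:centers} and~\ref{lem:nostar} give
\[
\eps|U^*|\le\sum_a\mu_a|U^*_a|\le\sqrt B\,M\sum_a\frac{x_a}{k}\Big[\kappa^2\Big(\frac{|O\cap N(a)|}{\kappa^5}+1\Big)+\kappa^5b_a\Big]\enspace.
\]
By Lemma~\ref{lem:graph}, $\sum_a(x_a/k)|O\cap N(a)|\le4\kappa^2|O|\le8\kappa^2W$. Also, $\sum_ax_a\le W$. Together with Lemma~\ref{lem:overloaded}, these bounds yield $\bE[|U^*|]=O(W/\kappa)$. The lemma now follows from Lemma~\ref{lem:bad}.
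\end{proof}

\subsection{Turning Failures into Cuts}\label{ssc:cut}

We use the ellipsoid method in its standard round-or-cut form~\cite[Chapter~6]{GLS}. Suppose that every query is answered by a violated inequality of polynomially bounded encoding length. Then the method stops after polynomially many queries, and the inequalities it has received have no common solution.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For every integer power $W$ of $1-\eps$ in the range $[1,B|V|]$, we run the ellipsoid method and answer a query $x$ as follows. If $x\notin\cP$ or $\sum_vw_vx_v\ne W$, we return a violated constraint. Otherwise, we start with empty graphs and execute Algorithm~\ref{alg:round} repeatedly, applying its updates. If an execution succeeds, we record its set $S$ and move to the next value of $W$. If $q$ consecutive executions fail, with sets $U_1,\dotsc,U_q$, we return the inequality
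\begin{equation}\label{eq:cut}
\sum_{j=1}^qy(U_j)\le3\xi Wq
\end{equation}
in the variables $y$. Here $q\triangleq C(|V|+k)$ for a large constant $C$ depending on $\eps$. By Lemma~\ref{lem:Ularge}, $x$ violates~\eqref{eq:cut}. By Lemma~\ref{lem:graph}, each query involves at most $2\kappa^2q$ executions, so the total running time is polynomial. The output is the heaviest recorded set, or $\emptyset$ if there is none.

Let $O\neq\emptyset$ be a robust feasible set, and consider a value $W$ with $(1-\eps)w(O)\le W\le w(O)$. The point $y^*\triangleq(W/w(O))\cdot\mathbf 1_O$ lies in $\cP$ and has weight $W$. For fixed $x$ and fixed graphs, different executions give independent variables $|O\cap U|\in[0,2W]$, whose expectations are at most $2\xi W$ by Lemma~\ref{lem:Usmall}. By Hoeffding's inequality, the probability that these graphs lead to a cut~\eqref{eq:cut} violated by $y^*$ is at most $e^{-\xi^2q/2}$.

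Only polynomially many queries and graphs are encountered. Thus, for large enough $C$, with probability at least $1-\eps$ the point $y^*$ obeys all the returned inequalities. In this event some execution must succeed, and its set has weight at least $(1-40\eps)\cdot4W/k\ge(1-41\eps)\cdot4w(O)/k$.
\end{proof}

\section{Algorithm for General Submodular Functions}\label{sec:general}

We now prove Theorem~\ref{thm:main}. We first compute a reference set $R$, whose marginals give rough estimates of the elements' contributions. These estimates split $E$ into buckets, which are handled by the main algorithm from the heaviest to the lightest. Since $f$ need not be monotone, we make sure that every element is used with only a small probability.

\paragraph{The reference set.} Start with $R=\emptyset$. While some element $e$ that has not yet been considered has $f(e\mid R)>0$ and can be feasibly added to $R$, consider such an element of maximum marginal, and add it to $R$ with probability $1/\kappa$. This is the sampling greedy algorithm of~\cite{FHK}. For the final set $R$, let $\ow(e)\triangleq\max\{0,f(e\mid R)\}$.

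\begin{lemma}\label{lem:reference}
Every feasible set $O$ obeys $\bE[\ow(O)]\le(k+\kappa)\,\bE[f(R\mid\emptyset)]$.
\end{lemma}
\begin{proof}
The marginals of all considered elements, taken when they are considered, sum to $\kappa\,\bE[f(R\mid\emptyset)]$ in expectation. This bounds the contribution of the considered elements of $O$.

For $\theta>0$, let $R_\theta$ consist of the elements that were added to $R$ with a marginal larger than $\theta$. Elements are considered in non-increasing order of their marginals. Thus, an element that is never considered and has $\ow(e)>\theta$ cannot be added to $R_\theta$. By Observation~\ref{obs:nullity}, $O$ has at most $k|R_\theta|$ such elements. Integrating over $\theta$ bounds the contribution of the unconsidered elements of $O$ by $kf(R\mid\emptyset)$.
\end{proof}

\paragraph{Buckets and items.} Let $\Gamma$ be the set of integer powers of $(1-\eps)^2$. The \emph{class} of an element with $\ow(e)>0$ is the integer $s$ for which $\eps^{-2s}\le\ow(e)<\eps^{-2(s+1)}$. Choose a uniformly random residue modulo $1/\eps$, and discard the classes with this residue. A \emph{bucket} consists of the elements in a maximal run of consecutive remaining classes. Each element $e$ in a bucket gets one item of weight $\omega$ for every $\omega\in\Gamma\cap[\eps\ow(e),\ow(e)]$. From here on, $w$ denotes these unscaled item weights.

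Let $[\alpha_b,\beta_b)$ be the range of $\ow$ that defines bucket $b$, and let $\theta_b$ be the smallest value in $\Gamma$ that is at least $\eps\alpha_b$. The item weights of the bucket lie in $[\theta_b,\beta_b]$, and $\beta_b\le B\theta_b$.

\begin{algorithm}[ht]
Compute $R$, the buckets and the items. Let $S\gets\emptyset$.\;
\For{every non-empty bucket $b$, from the heaviest to the lightest}{
  \For{$j=1$ \KwTo $\kappa$}{
    Let $V$ be the items of $b$ that share no element with $S_b^1,\dotsc,S_b^{j-1}$.\;
    Contract $S$ in every matroid, and make the copies of each element parallel.\;
    Let $S_b^j$ be the output of Proposition~\ref{prop:main} on $V$, with the weights $w/\theta_b$ and the function $g\triangleq f(\cdot\mid R\cup S)/\theta_b$.\;
  }
  Choose $S_b$ uniformly at random from $S_b^1,\dotsc,S_b^\kappa$, and update $S\gets S\cup S_b$.\;
}
\Return the better of $R$ and $S$.
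\caption{\textsc{Bucketing Algorithm} $(E,f,\{\cM_i\})$}\label{alg:bucket}
\end{algorithm}

We identify the items chosen by Algorithm~\ref{alg:bucket} with their underlying elements. Let $S_{<b}$ be the value of $S$ before bucket $b$ is processed, and let $S$ denote its final value. The set $S$ is feasible and disjoint from $R$, so
\[
f(S)\ge f(S\mid R)=\sum_bf(S_b\mid R\cup S_{<b})\ge w(S)\enspace.
\]
If $\bE[f(R)]$ or $\bE[w(S)]$ exceeds $4\OPT/k$, then there is nothing left to prove. We therefore assume that
\begin{equation}\label{eq:assume}
f(\emptyset)\le\bE[f(R)]\le4\OPT/k\qquad\text{and}\qquad\bE[w(S)]\le4\OPT/k\enspace.
\end{equation}

Fix an optimal solution $O$ of minimum size and an order on it, and let $O_{<o}$ be the set of predecessors of $o$. Following~\cite{FW}, let $u(o)\triangleq f(o\mid O_{<o})$. These values sum to $\OPT-f(\emptyset)$, and they are positive by submodularity and the minimality of $O$. Let $\omega(o)$ be the largest value in $\Gamma$ that is at most $(1-\eps)u(o)$. We say that a set $P$ \emph{spoils} $o$ if
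\[
f(o\mid P\cup O_{<o})<\omega(o)\enspace.
\]
Every set containing $o$ spoils it. By submodularity, if $P$ spoils $o$, then so does every superset of $P$.

\begin{lemma}\label{lem:spoil}
Let $P$ be a random set with $\bE[f(P)]=O(\OPT/k)$ that contains each element with probability at most $3/\kappa$. Then the expected $\omega$-weight of the elements spoiled by $P$ is $O(\OPT/\kappa)$.
\end{lemma}
\begin{proof}
The differences $u(o)-f(o\mid P\cup O_{<o})$ are non-negative, and exceed $\eps\,\omega(o)$ for spoiled elements. Their sum is $f(O)-f(\emptyset)-f(O\cup P)+f(P)$. By Lemma~\ref{lem:BFNS}, this sum is at most $3\OPT/\kappa+O(\OPT/k)$ in expectation.
\end{proof}

Let $O_b$ consist of the elements $o\in O$ in bucket $b$ that have an item of weight $\omega(o)$. We identify $o$ with this item.

\begin{lemma}\label{lem:kept}
It holds that $\bE[\sum_b\omega(O_b)]\ge(1-9\eps-O(1/\kappa))\cdot\OPT$.
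\end{lemma}
\begin{proof}
We have $\omega(O)\ge(1-3\eps)(\OPT-f(\emptyset))$. The elements with $\omega(o)>\ow(o)$ are spoiled by $R$, so their expected weight is $O(\OPT/\kappa)$ by Lemma~\ref{lem:spoil}. The elements with $\omega(o)<\eps\ow(o)$ have expected weight at most $5\eps\OPT$ by Lemma~\ref{lem:reference} and~\eqref{eq:assume}. Every other element belongs to some $O_b$ unless its class is discarded, which happens with probability $\eps$.
\end{proof}

The sets $O_b$ need not be robust, but their total deviation from robustness is small. Condition on the history before bucket $b$ is processed. Consider the random subsets $P_b$ of this bucket that always have size at most $4\omega(O_b)/(k\theta_b)$ and contain each element with probability at most $1/\kappa$. Let $\gamma_b$ be the maximum, over these random sets, of the expected $\omega$-weight of the elements of $O_b$ spoiled by $R\cup S_{<b}\cup P_b$.

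\begin{lemma}\label{lem:gamma}
It holds that $\bE[\sum_b\gamma_b]=O(\OPT/\kappa)$.
\end{lemma}
\begin{proof}
For each bucket, draw $P_b$ from a distribution attaining $\gamma_b$, and let $P\triangleq R\cup S\cup\bigcup_bP_b$. Then $\bE[\sum_b\gamma_b]$ is at most the expected weight spoiled by $P$, so it suffices to verify the conditions of Lemma~\ref{lem:spoil}. Each element lies in at most one bucket. Hence, it belongs to each of $R$, $S$ and $\bigcup_bP_b$ with probability at most $1/\kappa$. Moreover, by submodularity,
\[
f(P)\le f(R)+\ow(S)+\sum_b\beta_b|P_b|\le f(R)+\frac{w(S)}{\eps}+\frac{4B\cdot\OPT}{k}\enspace,
\]
which is $O(\OPT/k)$ in expectation by~\eqref{eq:assume}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k$ is below the threshold assumed in Section~\ref{sec:alg}, then we use the polynomial time $O(k)$-approximation of~\cite[Theorem~1.2]{FW} for non-negative submodular functions over matroid $k$-parity constraints. Its ratio is then $O_\eps(1)$. Otherwise, we use Algorithm~\ref{alg:bucket}, which makes at most $\kappa|E|$ calls to the main algorithm, each with $O(|E|)$ items.

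Consider the $j$-th call for bucket $b$. Remove at most $k|S_{<b}|$ elements from $O_b$ so that the rest can be added to $S_{<b}$, and remove also the elements of $S_b^1,\dotsc,S_b^{j-1}$. The resulting set $O'$ is feasible for this call. Since $\beta_b\le B\theta_b$,
\[
\omega(O')\ge\omega(O_b)-k\beta_b|S_{<b}|-B\sum_{j'=1}^\kappa w(S_b^{j'})\enspace.
\]
If $T\subseteq O'$ has no element spoiled by $R\cup S_{<b}\cup P$, then submodularity gives $f(T\mid R\cup S_{<b}\cup P)\ge\omega(T)$. Hence, $\theta_b\cdot\sigma_{O'}(P)$ is at most the weight that $R\cup S_{<b}\cup P$ spoils in $O_b$. It follows that either $O'$ is robust, or $\omega(O')\le2\gamma_b/\xi$. In both cases, conditioned on the history, Proposition~\ref{prop:main} gives
\[
\bE[w(S_b^j)]\ge\rho\cdot\big(\omega(O')-2\gamma_b/\xi\big)\enspace,\qquad\text{where }\rho\triangleq(1-42\eps)\cdot4/k\enspace.
\]

An item $v\in S$ has $w_v\ge\eps\ow(v)$, and a discarded class separates its bucket from the next one. Thus, the values $\beta_b$ of the lighter buckets are at most $\eps w_v$. They also decrease geometrically, and so they sum to at most $2\eps w_v$. This shows that $\sum_b\beta_b|S_{<b}|\le2\eps\,w(S)$. Averaging over $j$ and summing over $b$, we now get
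\[
\bE[w(S)]\ge\rho\cdot\bE\Big[\sum_b\omega(O_b)-(2\eps k+B\kappa)\,w(S)-\frac2\xi\sum_b\gamma_b\Big]\ge\rho\cdot\big(1-17\eps-O(1/\kappa)\big)\cdot\OPT\enspace,
\]
where the second inequality follows from~\eqref{eq:assume} and Lemmata~\ref{lem:kept} and~\ref{lem:gamma}. Since $k$ is large, this implies $\bE[f(S)]\ge(1-60\eps)\cdot4\OPT/k$. The theorem follows by rescaling $\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFNS}
N.~Buchbinder, M.~Feldman, J.~Naor, and R.~Schwartz.
\newblock Submodular maximization with cardinality constraints.
\newblock In {\em SODA}, 2014.

\bibitem{CFLP}
R.~D. Carr, L.~K. Fleischer, V.~J. Leung, and C.~A. Phillips.
\newblock Strengthening integrality gaps for capacitated network design and covering problems.
\newblock In {\em SODA}, 2000.

\bibitem{FHK}
M.~Feldman, C.~Harshaw, and A.~Karbasi.
\newblock Greed is good: Near-optimal submodular maximization via greedy optimization.
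\newblock In {\em COLT}, 2017.

\bibitem{FW}
M.~Feldman and J.~Ward.
\newblock Submodular maximization over a matroid $k$-intersection: Multiplicative improvement over greedy.
\newblock arXiv:2602.08473, 2026.

\bibitem{FNW}
M.~L. Fisher, G.~L. Nemhauser, and L.~A. Wolsey.
\newblock An analysis of approximations for maximizing submodular set functions---II.
\newblock {\em Mathematical Programming Studies}, 8:73--87, 1978.

\bibitem{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\newblock {\em Geometric Algorithms and Combinatorial Optimization}.
\newblock Springer, 1988.

\bibitem{HM}
M.~Hajiaghayi and D.~Mittal.
\newblock Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection.
\newblock arXiv:2612.07662, 2026.

\bibitem{Hu}
M.~Hu, J.~Ma, J.~Wu, A.~Zhang, and Y.~Chen.
\newblock Almost tight bound for weighted $k$-set packing.
\newblock arXiv:2612.06893, 2026.

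\bibitem{LST}
E.~Lee, O.~Svensson, and T.~Thiery.
\newblock Asymptotically optimal hardness for $k$-set packing and $k$-matroid intersection.
\newblock In {\em STOC}, 2025.

\bibitem{LSV10}
J.~Lee, M.~Sviridenko, and J.~Vondr\'ak.
\newblock Submodular maximization over multiple matroids via generalized exchange properties.
\newblock {\em Mathematics of Operations Research}, 35(4):795--806, 2010.

\bibitem{LSV13}
J.~Lee, M.~Sviridenko, and J.~Vondr\'ak.
\newblock Matroid matching: The power of local search.
\newblock {\em SIAM J. Computing}, 42(1):357--379, 2013.

\bibitem{MZ}
D.~Minzer and K.~Z. Zheng.
\newblock Near optimal hardness of approximating $k$-CSP.
\newblock arXiv:2510.23991, 2025.

\bibitem{ST25}
N.~Singer and T.~Thiery.
\newblock Better approximation for weighted $k$-matroid intersection.
\newblock In {\em STOC}, 2025.

\bibitem{ST26}
N.~Singer and T.~Thiery.
\newblock Submodular maximization over many matroids via ordered local search.
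\newblock arXiv:2607.00843, 2026.

\bibitem{TZ}
M.~Taziki and R.~Zenklusen.
\newblock Improved approximation for weighted $k$-set packing via a simple two-phase approach.
\newblock arXiv:2611.20724, 2026.

\bibitem{Ward}
J.~Ward.
\newblock A $(k+3)/2$-approximation algorithm for monotone submodular $k$-set packing and general $k$-exchange systems.
\newblock In {\em STACS}, 2012.

\end{thebibliography}

\end{document}
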